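\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\delbar}{\overline\partial}
\newcommand{\ddb}{i\partial\overline\partial}
\newcommand{\U}{\mathcal{U}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\gcy}{g^{\mathrm{CY}}}
\newcommand{\gsd}{g^{\mathrm{sd}}}
\newcommand{\gbh}{g^{\mathrm{bh}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{prop}{Proposition}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}

\title{Einstein non-rigidity of Cheng--Yau metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a bounded strictly pseudoconvex domain in $\C^2$ which carries infinitely many pairwise non-isometric Einstein metrics, all asymptotic to its Cheng--Yau metric. The same holds for every nearby domain. Thus Rollin's rigidity theorem for the ball does not extend to strictly pseudoconvex domains. We open a real hyperbolic cusp along a collapsed torus, and close it again by Dehn fillings which do not change the domain.
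\end{abstract}

\maketitle

\section{Introduction}

On a closed four-manifold which is real or complex hyperbolic, every Einstein metric is the locally symmetric one, up to scale and diffeomorphism. This is due to Besson, Courtois and Gallot \cite{BCG} in the real case and to LeBrun \cite{L} in the complex case.

A bounded strictly pseudoconvex domain also has a preferred Einstein metric, the complete K\"ahler--Einstein metric $\gcy$ of Cheng and Yau \cite{CY}. Rollin \cite{R} asked whether it is unique as an Einstein metric. The behaviour at infinity has to be prescribed, because deforming the CR structure of the boundary produces other Einstein metrics \cite{Bi,M1}. Under this condition Rollin proved uniqueness for the unit ball of $\C^2$, using the Seiberg--Witten equations.

We show that the answer is negative in general. Einstein metrics are normalized by $\Ric=-3g$, and $t$ denotes the distance to a base point.

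\begin{theo}\label{theo1}
There are a bounded strictly pseudoconvex domain $\Omega\subset\C^2$ with smooth boundary and infinitely many pairwise non-isometric Einstein metrics $g$ on $\Omega$ which satisfy, near infinity,
\begin{equation}\label{asympt}
g=\gcy+e^{-\delta t}h,\qquad \delta>0,
\end{equation}
where $h$ and all its derivatives are bounded with respect to $\gcy$. None of these metrics is K\"ahler, for any complex structure.
\end{theo}

\emph{Remark}: condition \eqref{asympt} is exactly the hypothesis of the rigidity theorem of \cite{R}. The domain is not exceptional: the theorem holds on a non-empty open set of domains, so the boundary can be taken real analytic (Corollary~\ref{coropen}).

\medskip
For asymptotically \emph{real} hyperbolic Einstein metrics, non-uniqueness goes back to Hawking and Page \cite{HP}. Infinite families with one conformal infinity were obtained by Dehn filling by Anderson \cite{A1}, Craig \cite{Cr}, and Li and Liu \cite{LL}, the last of whom start from half conformally flat metrics with a cusp. Matsumoto \cite{M2} asked for an example of non-uniqueness in the asymptotically complex hyperbolic setting. Rollin's question demands more than such an example. The CR manifold must bound a domain of $\C^n$, and the competing metrics must live on that domain, with the given identification of the boundary. A Dehn filling usually changes this identification.

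Our domains $\Omega_L$, defined in Section~\ref{secdomain}, lie in the complement of the conic $z_1z_2=1$. They contain the origin and the torus
$$T=\{|z_1|=1,\ |z_1z_2-1|=e^{-L}\}.$$
As $L\to\infty$ the torus collapses. Around it the Cheng--Yau metric converges, on a covering, to that of the tube over a disc. A weighted $\delbar$-estimate shows that the linearized Einstein operator remains uniformly positive.

In Section~\ref{secsd} we write down a second Einstein metric with the same infinity as the tube. It is self-dual, it belongs to the family of Calderbank and Pedersen \cite{CP}, and it has a real hyperbolic cusp in place of the central torus. We graft it into $\Omega_L$, and then close the cusp by the method of Anderson \cite{A2} and Bamler \cite{Ba}. Both steps use the perturbation result of Section~\ref{secpert}.

This gives a more general statement. A \emph{slope} is a primitive class $\s\in H_1(T^3,\Z)$, where $T^3$ bounds a tubular neighbourhood of $T$. Let $X_\s$ be obtained from $\Omega_L$ by replacing this neighbourhood with $D^2\times T^2$, so that $\partial D^2$ represents $\s$.

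\begin{theo}\label{theo2}
Let $L$ be large enough.
\begin{enumerate}
\item The manifold $\Omega_L\setminus T$ carries a complete Einstein metric which satisfies \eqref{asympt} near $\partial\Omega_L$ and is asymptotic to a real hyperbolic cusp near $T$.
\item For all but finitely many slopes, $X_\s$ carries a non-K\"ahler Einstein metric $g_\s$ which satisfies \eqref{asympt}. The infimum of the volumes of its unit balls is comparable to $|\s|^{-3}$.
\end{enumerate}
\end{theo}

Theorem~\ref{theo1} follows in Section~\ref{secproof1}, because infinitely many $X_\s$ are diffeomorphic to $\Omega_L$ relative to the boundary. This is a form of Gompf's fishtail lemma \cite[Lemma 2.2]{G}, and it is the reason for including the origin in the domain.

The torus $T$ is homologically non-trivial, and we use the real dimension four throughout. Rollin's question is therefore not decided here for contractible domains, nor in $\C^n$ for $n\geq3$.

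\section{Cheng--Yau metrics -- collapse of a torus}\label{secdomain}

\subsection{Conventions}
The K\"ahler form $\ddb U$ corresponds to the metric $2\Re\sum U_{j\bar k}\,dz_j\,d\bar z_k$. The potential $-\log(1-|z|^2)$ gives the complex hyperbolic metric, whose curvature in a unitary frame is
\begin{equation}\label{curvch}
R_{j\bar kl\bar m}=-\delta_{jk}\delta_{lm}-\delta_{jm}\delta_{kl}.
\end{equation}
When we compare metrics, an estimate $O(\cdot)$ applies to all covariant derivatives as well. We fix a smooth function $\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$.

For any metric $g$ put $P_g=\Delta_{\mathrm{Lich}}+6$, where $\Delta_{\mathrm{Lich}}$ is the Lichnerowicz Laplacian on symmetric $2$-tensors. If $g$ is Einstein, then $P_g=\nabla^*\nabla-2\mathring R$. We say that $g$ has \emph{gap} $\lambda>0$ if
$$\langle P_gh,h\rangle_{L^2}\geq\lambda\|h\|_{L^2}^2$$
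for every compactly supported $h$. We shall often use the identity
\begin{equation}\label{ims}
\langle Ph,W^2h\rangle=\langle P(Wh),Wh\rangle-\int|dW|^2|h|^2,
\end{equation}
valid for a Lipschitz function $W$.

\begin{lemma}\label{lemloc}
Let $X=X_1\cup X_2$ be an open cover, and let $\chi_1^2+\chi_2^2=1$ with $\chi_j$ supported in $X_j$. Let $g_j$ be a metric on $X_j$ with gap $\lambda$ and $|\Rm|\leq C_0$. Let $g$ be a metric on $X$. If $\|g-g_j\|_{C^2(X_j)}$ and $\sup|d\chi_j|_g$ are small enough in terms of $\lambda$ and $C_0$, then $g$ has gap $\lambda/2$.
\end{lemma}

\begin{proof}
On tensors supported in $X_j$, the quadratic forms of $P_g$ and $P_{g_j}$ differ by at most a small multiple of $\|\nabla h\|^2+\|h\|^2$. This quantity is bounded by $C\langle P_{g_j}h,h\rangle$. So $g$ has gap $3\lambda/4$ on each $X_j$. Now add the identities \eqref{ims} for $W=\chi_1$ and $W=\chi_2$.
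\end{proof}

In particular a gap persists under $C^2$-small changes of the metric.

\subsection{The domains}
Put $w=z_1z_2-1$, $u=\log|w|$ and $s=\log|z_1|$. These functions are invariant under the circle action
\begin{equation}\label{action}
(z_1,z_2)\longmapsto(e^{i\alpha}z_1,e^{-i\alpha}z_2).
\end{equation}
The pair $(z_1,w)$ identifies $\{0<|w|<1\}$ with the product of $\C^*$ and a punctured disc. Consider
$$\rho'=u+s^2-c\quad(0<|w|<1),\qquad \rho''=2u+\log(1+|z|^2)-b\quad(w\neq0).$$
The function $\rho'$ is plurisubharmonic, and $\rho''$ is strictly so. We join them with the regularized maximum
$${\max}^*(a,a')=\tfrac12\big(a+a'+\kappa(a-a')\big),$$
where $\kappa$ is smooth, convex, and equal to $|\cdot|$ outside $(-1,1)$. It lies between $\max$ and $\max+\frac12$.

Take $b=4$ and let $\mathcal D=\{w\neq0,\ \rho''<1\}$. The set $\{|w|=\frac12,\ \rho''\leq1\}$ is compact, so we may choose $c\geq4$ such that $\rho'<\rho''-1$ on it. Then
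$$\rho={\max}^*(\rho',\rho'')\ \text{ for }|w|\leq\tfrac12,\qquad\rho=\rho''\ \text{ for }|w|\geq\tfrac12$$
is a smooth invariant plurisubharmonic function on $\mathcal D$, and $\rho\geq\rho''$. By Sard's theorem we can lower $b$ and $c$ by the same small amount so that $0$ is a regular value of $\rho$. We record three properties.

First,
\begin{equation}\label{levi}
\ddb\rho+i\partial\rho\wedge\delbar\rho>0.
\end{equation}
Indeed $\rho$ is strictly plurisubharmonic wherever the derivative of $\max^*$ in its second variable is positive. Elsewhere $\partial\rho=\partial u+2s\,\partial s$ and $\ddb\rho\geq2i\partial s\wedge\delbar s$.

Second, $\log(1+|z|^2)\leq2|s|+\log5$ when $|w|\leq\frac12$, so $\rho'-\rho''\geq-u-C$ there. Hence there is $u_0<-2$ such that $\rho=\rho'\geq\rho''+1$ for $u\leq u_0$.

Third, $\rho<-1$ on the arc $z_1=z_2\in[0,1)$, which joins the origin to $\{u<u_0\}$.

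\medskip
For a large integer $L$ set
$$\rho_L=\rho+\frac{u^2}{2L},$$
and let $\Omega_L$ be the component of $\{\rho_L<0\}$ which contains the origin. The new term makes $\rho_L$ strictly plurisubharmonic. We describe $\Omega_L$ in two overlapping parts.

The \emph{cap} $\{u\geq u_0-2\}$ lies in a fixed compact subset of $\mathcal D$. On a neighbourhood of this compact set, $\rho_L\to\rho$ smoothly.

On the \emph{tube part} $\{u<u_0\}$, put $M^2=c+L/2$ and
$$\zeta=\sigma+i\theta=\Big(\frac{\log z_1}{M},\ \frac{L+\log w}{M\sqrt{2L}}\Big).$$
Then $\rho_L=M^2(|\sigma|^2-1)$. Let
$$\U=\{\zeta\in\C^2:|\sigma|<1\}$$
be the tube over the unit disc. The tube part of $\Omega_L$ is the quotient of $\U\cap\{\sigma_2<\sigma_L\}$ by a rectangular lattice $\Lambda_L\subset i\R^2$, where
$$\sigma_L=\frac{L+u_0}{\sqrt{L^2+2cL}}\longrightarrow1.$$
This quotient is connected, and the arc above joins it to the origin. Both sides of $\Lambda_L$ tend to $0$, and we denote its covolume by $\nu_L$.

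Thus $\Omega_L$ is a bounded strictly pseudoconvex domain with smooth boundary, invariant under \eqref{action}. The torus $T$ of the introduction is $\{\sigma=0\}$.

\subsection{Bounded geometry}
A K\"ahler surface has \emph{bounded geometry} if each point is the image of $0$ under a local biholomorphism from the unit ball such that the pulled back metric is uniformly equivalent to the Euclidean metric and uniformly bounded in every $C^m$. These charts need not be injective. In this section all constants are independent of $L$.

Let $\hat g_L$ be the metric with K\"ahler form $\hat\omega_L=-\ddb\log(-\rho_L)$.

\begin{lemma}\label{lemgeom}
\begin{enumerate}
\item The metrics $\hat g_L$ have uniformly bounded geometry, and their unit balls have volume at least $\nu_L/C$. Moreover $\Ric(\hat\omega_L)+3\hat\omega_L=-\ddb F_L$, with $F_L$ uniformly bounded in every $C^m$.
\item There are uniformly bounded plurisubharmonic functions $\psi_L$ on $\Omega_L$ with the following property. For each $\epsilon>0$ there is $c_\epsilon>0$ such that, at every point, either the curvature of $\hat g_L$ is $\epsilon$-close to \eqref{curvch}, or $\ddb\psi_L\geq c_\epsilon\hat\omega_L$.
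\end{enumerate}
\end{lemma}

\begin{proof}
We recall the scaling argument behind \cite[\S1]{CY}. Let $\varrho$ be a plurisubharmonic function which satisfies \eqref{levi} and has $0$ as a regular value. At a point of $\{\varrho=0\}$ there are holomorphic coordinates in which
$$\varrho=\Re v_2+|v_1|^2+O(|v_2||v|+|v|^3).$$
As $d\to0$, the function $d^{-1}\varrho(\sqrt d\,v_1,dv_2)$ converges smoothly on compact sets to $\Re v_2+|v_1|^2$. Hence, within a compact subset of $\{\varrho\leq0\}$, the form $\omega=-\ddb\log(-\varrho)$ has bounded geometry with injective charts. Smooth functions are bounded in every $C^m(\omega)$, and the curvature tends to \eqref{curvch} as $\varrho\to0$. Expanding the determinant shows that $(-\varrho)^3\omega^2$ is smooth and positive up to the boundary. All this is uniform when $\varrho$ varies in a $C^\infty$-compact family of such functions.

We apply this to $\rho_L$ on the cap, and to $|\sigma|^2-1$ on $\overline\U$, which is compact modulo translations. Since $|du|\leq C$ on the cap, the two parts overlap over a definite width. This proves that the geometry is uniformly bounded.

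A small metric ball of fixed radius in $\U$ has volume bounded below and Euclidean diameter bounded above. It covers its image modulo $\Lambda_L$ at most $C/\nu_L$ times, which gives the volume bound.

Define $F_L$ by $(-\rho_L)^3\hat\omega_L^2=e^{F_L}|w|^{-2}\vol_{\mathrm{euc}}$. It is bounded in every $C^m$ on the cap. The form $w^{-1}dz_1\wedge dz_2$ is a constant multiple of $d\zeta_1\wedge d\zeta_2$, so on the tube part $F_L$ equals $\log(1+|\sigma|^2)$ plus a constant. That constant is bounded because the two parts overlap.

For the second statement take $\psi_L=e^{\rho''}+\rho_L/M^2$. It is uniformly bounded, since $\rho''<0$ on $\Omega_L$. Given $\epsilon$, there is $d>0$ such that the curvature is $\epsilon$-close to \eqref{curvch} outside two sets. One is $\{\rho_L\leq-d\}$ in the cap, where $\ddb e^{\rho''}\geq c_\epsilon\hat\omega_L$. The other is $\{|\sigma|\leq1-d\}$ in the tube part, where $\ddb\rho_L/M^2=\ddb|\sigma|^2\geq c_\epsilon\hat\omega_L$.
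\end{proof}

We use the theorem of Cheng and Yau in the following form \cite[Theorem 4.4 and its proof]{CY}. Suppose $\hat\omega$ has bounded geometry and $F$ is bounded in every $C^m$. Then the equation
\begin{equation}\label{ma}
(\hat\omega+\ddb v)^2=e^{3v-F}\hat\omega^2
\end{equation}
has a unique solution $v$ which is bounded in every $C^m$ and for which $\hat\omega+\ddb v$ is uniformly equivalent to $\hat\omega$. The bounds on the solution depend only on the bounds on the data.

For the data of Lemma~\ref{lemgeom}, this produces the Cheng--Yau metric of $\Omega_L$, which we now call $g_L$. On $\U$ it produces a K\"ahler--Einstein metric $g_\U$.

\begin{prop}\label{propconv}
The metrics $g_L$ are uniformly equivalent to $\hat g_L$ and uniformly bounded in every $C^m(\hat g_L)$. For each $\epsilon>0$, they converge to $g_\U$ uniformly with all derivatives on $\{|\sigma|\leq1-\epsilon\}$.
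\end{prop}

\begin{proof}
Only the convergence remains to be proved. Lift the solutions $v_L$ of \eqref{ma} to $\U\cap\{\sigma_2<\sigma_L\}$. After adding bounded constants, they solve the equation which defines $g_\U$. They obey uniform bounds, so every subsequence has a further subsequence which converges smoothly on compact subsets of $\U$. By uniqueness the limit is the solution on $\U$. The convergence is uniform in $\theta$ because $v_L$ is $\Lambda_L$-periodic.
\end{proof}

\subsection{Spectral gap}
The link between the non-degeneracy of $\gcy$ and the cohomology of the tangent bundle is used in \cite{BR,M1}. We need a uniform version.

\begin{prop}\label{propgap}
The metrics $g_L$ have a gap independent of $L$.
\end{prop}

\begin{proof}
On a K\"ahler--Einstein manifold, $P$ preserves the splitting of symmetric tensors into Hermitian and skew-Hermitian parts, and Koiso's formulas identify it on each part \cite[12.92--12.93]{Be}. Hermitian tensors correspond to $(1,1)$-forms, on which $P$ is the Hodge Laplacian plus $6$. Skew-Hermitian tensors correspond to certain $(0,1)$-forms $I$ with values in $T^{1,0}$, on which $P=2(\delbar\,\delbar^*+\delbar^*\delbar)$. So it suffices to prove
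\begin{equation}\label{dolb}
\|I\|^2\leq C\big(\|\delbar I\|^2+\|\delbar^*I\|^2\big)
\end{equation}
for all compactly supported $(0,1)$-forms with values in $T^{1,0}$.

For a complete metric, compactly supported forms are dense in the graph norm. Decomposing $I$ along $\ker\delbar$ and its orthogonal complement, one sees that \eqref{dolb} is equivalent to the following two statements about the $L^2$ complex.
\begin{itemize}
\item Every closed $I$ equals $\delbar Z$ for some $Z$ with $\|Z\|\leq C\|I\|$.
\item Every $I$ in the domain of $\delbar$ lies within distance $C\|\delbar I\|$ of a closed form.
\end{itemize}
Neither statement involves the adjoint. Therefore, at the cost of a controlled change of $C$, we may replace the metrics on $\Omega_L$ and on the bundle $T^{1,0}$ by uniformly equivalent ones. We take $\hat g_L$ on $\Omega_L$ and $e^{A\psi_L}\hat g_L$ on the bundle, where $A>0$ is a constant.

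By the Bochner--Kodaira--Nakano inequality \cite[Ch.~VII]{D}, the quantity $\|\delbar I\|^2+\|\delbar^*I\|^2$ is at least the integral of
$$\sum R_{j\bar kl\bar m}I_{jl}\overline{I_{km}}-\sum R_{j\bar jl\bar m}I_{kl}\overline{I_{km}}+A\lambda_{\min}(\ddb\psi_L)\,|I|^2.$$
Here $R$ is the curvature of $\hat g_L$, and $\lambda_{\min}$ is the least eigenvalue with respect to $\hat\omega_L$. For the tensor \eqref{curvch} the first two terms add up to
$$2|I|^2-\sum I_{jk}\overline{I_{kj}}\geq|I|^2,$$
as in Calabi and Vesentini \cite{CV}. So they are at least $\frac12|I|^2$ where $R$ is close enough to \eqref{curvch}. At the other points they are at least $-C|I|^2$, and there $\lambda_{\min}\geq c_\epsilon$ by Lemma~\ref{lemgeom}. Hence one large value of $A$, independent of $L$, makes the whole expression at least $\frac12|I|^2$.
\end{proof}

\section{Model metrics -- cusp and black hole}\label{secsd}

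\subsection{The tube}
On $\U\setminus\{\sigma=0\}$ put $x=1-|\sigma|$, let $\phi$ be the polar angle of $\sigma$, and set
$$e_1=d\phi,\quad e_2=-\sin\phi\,d\theta_1+\cos\phi\,d\theta_2,\quad e_3=\cos\phi\,d\theta_1+\sin\phi\,d\theta_2.$$
For cyclic $(i,j,k)$ we have $de_i=n_i\,e_j\wedge e_k$, with $(n_1,n_2,n_3)=(0,1,1)$.

\begin{lemma}\label{lemtube}
As $x\to0$,
$$g_\U=\frac{dx^2+e_3^2}{2x^2}+\frac{1-\frac54x}{2x}\,e_1^2+\frac{1+\frac34x}{2x}\,e_2^2+O(x^2).$$
\end{lemma}

\begin{proof}
By uniqueness, $g_\U$ has a potential $U$ which depends only on $|\sigma|$. Thus
$$2g_\U=U''(dx^2+e_3^2)+U'\big(|\sigma|e_1^2+|\sigma|^{-1}e_2^2\big).$$
After adding a constant to $U$, the equation reads $U''U'=|\sigma|e^{3U}$.

The metric descends to $\U/2\pi i\Z^2$, which is a bounded strictly pseudoconvex domain in $(\C^*)^2$. On such a domain, by Lee and Melrose \cite{LM}, $U+\log x$ is smooth up to the boundary modulo a term which is $O(x^3\log x)$ together with its covariant derivatives. So $U=-\log x+c_0+c_1x+O(x^2)$. The equation gives $c_0=0$ and $1-c_1=3c_1$. Substituting $c_1=\frac14$ yields the formula.
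\end{proof}

\subsection{A self-dual metric with a cusp}
Calderbank and Pedersen \cite{CP} attach a self-dual Einstein metric to a local eigenfunction of the Laplacian of the hyperbolic plane. We use the Green function. For $r>0$ let
$$f(r)=\frac1\pi Q_{1/2}(\cosh r)=\tfrac12e^{-3r/2}\,{}_2F_1\big(\tfrac12,\tfrac32;2;e^{-2r}\big),\qquad p=-\frac{2f'}f,$$
where $Q_{1/2}$ is the Legendre function of the second kind. The series has positive coefficients, so $f>0$ and $p\geq3$. Legendre's equation $f''+\coth r\,f'=\frac34f$ becomes
\begin{equation}\label{ricc}
p'=\tfrac12(p^2-3)-p\coth r.
\end{equation}
Define $\gsd=a_0^2\,dr^2+a_1^2e_1^2+a_2^2e_2^2+a_3^2e_3^2$, where
$$a_0=\tfrac12\sqrt{p^2-1},\qquad a_1=\sqrt{p^2-1}\,\sinh r,$$
$$a_2=\frac{e^{-r/2}}f\sqrt{\frac{p-1}{p+1}},\qquad a_3=\frac{e^{r/2}}f\sqrt{\frac{p+1}{p-1}}.$$
We regard $\gsd$ as a metric on $\U\setminus\{\sigma=0\}$, by means of a decreasing diffeomorphism $r\mapsto x$ from $(0,\infty)$ to $(0,1)$ such that, for large $r$,
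$$x=\tfrac14\eta\,\big(1+\tfrac9{16}\eta\big),\qquad\eta=e^{-2r}.$$
It is invariant under translations in $\theta$, so it descends modulo $\Lambda_L$. For a flat metric $q$ in dimension three we write
$$g_q=y^{-2}(dy^2+q)$$
for the corresponding hyperbolic cusp.

\begin{prop}\label{propsd}
The metric $\gsd$ is Einstein and has $W^-=0$. As $r\to\infty$,
$$\gsd=g_\U+O(x^2).$$
As $r\to0$, with $y=\mathrm{const}-\log r$ and $q=4\,d\phi^2+\pi^2|d\theta|^2$,
$$\gsd=g_q+O(e^{-y/2}).$$
\end{prop}

\begin{proof}
Put
$$\beta_1=p\sinh r+\cosh r,\qquad\beta_2=e^{-r/2}/f,\qquad\beta_3=e^{r/2}/f.$$
From \eqref{ricc} and $(1/f)'=p/(2f)$ one checks that
$$\beta_i'=a_0a_i,\qquad\beta_j\beta_k-n_i\beta_i=a_ja_k.$$
So the forms $A_i=\beta_ie_i$ satisfy
$$dA_i-A_j\wedge A_k=\omega_i,\qquad\text{where}\quad\omega_i=a_0a_i\,dr\wedge e_i-a_ja_k\,e_j\wedge e_k.$$
The $\omega_i$ are the standard frame of $\Lambda^-$. Differentiating gives $d\omega_i=A_j\wedge\omega_k-A_k\wedge\omega_j$, and this equation characterizes the $A_i$ as the Levi-Civita connection forms of $\Lambda^-$. The curvature forms of $\Lambda^-$ are therefore the $\omega_i$ themselves. This means that $W^-$ and the trace-free Ricci tensor vanish.

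As $r\to\infty$ we have $f=\frac12e^{-3r/2}(1+\frac38\eta+O(\eta^2))$ and $p=3+\frac32\eta+O(\eta^2)$. Up to factors $1+O(\eta^2)$,
$$a_0^2=2\big(1+\tfrac98\eta\big),\quad a_1^2=\tfrac2\eta\big(1-\tfrac78\eta\big),\quad a_2^2=\tfrac2\eta\big(1-\tfrac38\eta\big),\quad a_3^2=\tfrac8{\eta^2}\big(1-\tfrac98\eta\big).$$
With our choice of $x$, this is the expansion of Lemma~\ref{lemtube}.

As $r\to0$ we have $\pi f=B_1(r^2)\,y+B_2(r^2)$ with $B_1,B_2$ smooth and $B_1(0)=1$. We choose the constant in $y$ so that $B_2(0)=0$. Then $p=\frac2{ry}(1+O(r^2y))$, and the coefficients of $\gsd$ agree with those of $g_q$ up to factors $1+O(ye^{-y})$. Each covariant derivative costs at most a factor $y$, which gives the stated estimate. The sectional curvature tends to $-1$ at this end, so the Einstein constant is $-3$.
\end{proof}

\subsection{The black hole}
We recall the filling model of \cite{A2,Ba}. Let $q$ be a flat metric on $T^3$, and let $\s$ be a slope of length $|\s|$. Write $q=n^2+q^\perp$, where $n$ is the parallel unit $1$-form in the direction of $\s$. Put $y_\s=3|\s|/4\pi$ and $V=1-(y/y_\s)^3$. The metric
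$$\gbh=y^{-2}\big(V^{-1}dy^2+Vn^2+q^\perp\big),\qquad0<y\leq y_\s,$$
is a smooth Einstein metric once the circles parallel to $\s$ are collapsed at $y=y_\s$. We call the resulting $2$-torus the \emph{core}. For $y\leq y_\s/2$,
\begin{equation}\label{bhasympt}
\gbh=g_q+O\big((y/y_\s)^3\big).
\end{equation}
Both $W^+$ and $W^-$ have eigenvalues $(y/y_\s)^3\cdot(1,-\frac12,-\frac12)$.

\begin{lemma}\label{lemmodels}
The metric $\gsd$ has gap $2$ on each quotient by $\Lambda_L$. The metrics $\gbh$ have a gap independent of $q$ and $\s$.
\end{lemma}

\begin{proof}
The argument for self-dual metrics is due to Biquard and Rollin \cite{BR}. Let $g$ be Einstein. On multiples of $g$ we have $P=\nabla^*\nabla+6$. On trace-free tensors, identified with $\Lambda^+\otimes\Lambda^-$,
$$P=\nabla^*\nabla-2-2W^+-2W^-.$$
View such a tensor as a self-dual $2$-form with values in $\Lambda^-$. The curvature of $\Lambda^-$ is anti-self-dual, so it does not appear in the Weitzenb\"ock formula for these forms. That formula shows that $\nabla^*\nabla-2W^+-4$ is a non-negative operator. Hence, for all compactly supported $h$,
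\begin{equation}\label{chiral}
\langle Ph,h\rangle\geq\int\big(2-2\lambda_{\max}(W^-)\big)|h|^2.
\end{equation}
This proves the first statement.

For $\gbh$ the weight in \eqref{chiral} is $2V$, which vanishes only on the core. Let $d$ be the distance to the core, and let $Z$ be the vector field $2\nabla(d^2)$ multiplied by a fixed cutoff function of $d$. Integration by parts gives $\|\nabla h\|^2\geq\int(\operatorname{div}Z-|Z|^2)|h|^2$. Since $2\mathring R\leq6$, we obtain
$$\langle Ph,h\rangle\geq\int\big(\operatorname{div}Z-|Z|^2-6\big)|h|^2.$$
This second weight is a fixed bounded function of $y/y_\s$, equal to $2$ on the core. A suitable convex combination of the two weights is therefore bounded below by a positive constant.
\end{proof}

\section{Perturbation to an Einstein metric}\label{secpert}

Our approximate solutions are collapsed, so we must keep track of the volume of balls. Let $(X,g_0)$ be a complete connected four-manifold and let $\nu>0$. We make two hypotheses.
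\begin{itemize}
\item[(H1)] The metric $g_0$ has gap $\lambda$, and $|\nabla^m\Rm|\leq C_m$ for all $m$.
\item[(H2)] Unit balls have volume at least $\nu/C_0$, except possibly in one \emph{cusp}. This is an end $[y_0,\infty)\times T^3$ on which $g_0$ is Einstein, lies within a factor $2$ of $g_q$, and satisfies $|\nabla^m(g_0-g_q)|\leq C_me^{-y/2}$. Here $q$ is a flat metric of volume $\nu$ and diameter at most $C_0$.
\end{itemize}
H\"older norms are computed after pulling back by exponential maps on balls of a fixed radius. We combine them with $L^2$ norms, in the spirit of \cite{FP,HJ}. As in \cite{Ba}, the shape of the cusp must be allowed to vary.

\begin{prop}\label{proppert}
There are $\epsilon_0,\delta,C>0$, depending only on $\lambda$, $y_0$ and the $C_m$, with the following property. Suppose that $E=\Ric(g_0)+3g_0$ has compact support and that
$$\epsilon:=\|E\|_{C^{0,\alpha}}+\nu^{-1/2}\|E\|_{L^2}\leq\epsilon_0.$$
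Then there is an Einstein metric $g=g_0+h$ with $\|h\|_{C^{2,\alpha}}\leq C\epsilon$. All derivatives of $h$ are bounded, and $h=O(e^{-\delta t})$ outside the cusp.

In the cusp, $g=g_{q'}+h_1$ for some flat metric $q'$. Here $y^2\nabla^jh_1\in L^2$ for $j\leq2$, and $h_1$ tends to $0$ with all its derivatives.
\end{prop}

\begin{proof}
We treat the case with a cusp. Without a cusp, take $y=1$ and $\tau=0$ below, and omit Step 1.

Write $P=P_{g_0}$. By (H1), $P:H^2\to L^2$ is an isomorphism with bounded inverse. We use two standard estimates which do not involve the injectivity radius. First, if $W>0$ and $|d\log W|$ is bounded, integration by parts gives
\begin{equation}\label{h2}
\sum_{j\leq2}\|W\nabla^jh\|_{L^2}\leq C\big(\|WPh\|_{L^2}+\|Wh\|_{L^2}\big).
\end{equation}
Second, if $B$ is a unit ball and $B'$ is the concentric ball of radius $\frac14$, then
\begin{equation}\label{mean}
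\|h\|_{C^{2,\alpha}(B')}\leq C\big(\|Ph\|_{C^{0,\alpha}(B)}+\vol(B)^{-1/2}\|h\|_{L^2(B)}\big).
\end{equation}
To get \eqref{mean}, bound $|h|$ by Moser iteration with the local Sobolev inequality of \cite{S}, and then apply the Schauder estimates.

Extend $y$ by the constant $y_0$ outside the cusp, and put $\chi_0=\chi(y/y_0)$. Let $\mathcal T$ be the five-dimensional space of tensors $\tau=y^{-2}q_1$, where $q_1$ is parallel and trace-free on $(T^3,q)$. Each $\tau$ has constant $g_q$-norm $|\tau|$. Let $\mathcal F$ be the space of tensors $f$, and $\mathcal E$ the space of tensors $h=\chi_0\tau+h'$, for which the following norms are finite:
\begin{align*}
\|f\|_{\mathcal F}&=\|f\|_{C^{0,\alpha}}+\nu^{-1/2}\|y^2f\|_{L^2},\\
\|h\|_{\mathcal E}&=|\tau|+\|h'\|_{C^{2,\alpha}}+\nu^{-1/2}\sum_{j\leq2}\|y^2\nabla^jh'\|_{L^2}.
\end{align*}
The decomposition of $h$ is unique, and $\mathcal E\subset H^2$.

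\medskip
\emph{Step 1: the linear equation in the cusp.} Let $\|f\|_{\mathcal F}\leq1$ and $h=P^{-1}f$, so that $\|h\|_{H^2}\leq C\nu^{1/2}$. In the cusp we have $P_{g_q}h=f_1$ with $\|y^2f_1\|_{L^2}\leq C\nu^{1/2}$, because the coefficients of $P-P_{g_q}$ are $O(e^{-y/2})$. Split $h=\bar h+h^\perp$, where $\bar h$ is the average over the translations of $T^3$. The operator $P_{g_q}$ respects this splitting.

The first eigenvalue of $(T^3,q)$ is bounded below. So on tensors of average zero, the quadratic form of $P_{g_q}$ is at least $\int(y^2/C-C)|\cdot|^2$. Apply \eqref{ims} to $h^\perp$ with $W=\chi_0\min(y,j)^2$. The factor $y^2/C-C$ is large outside a bounded range of $y$, and in that range $Wh^\perp$ is controlled by $\|h\|_{L^2}$. Letting $j\to\infty$ we obtain
$$\|y^2h^\perp\|_{L^2}\leq C\nu^{1/2}.$$

Now take $t=\log y$ as coordinate, and write $\bar h$ in the orthonormal frame $\partial_t$, $y\partial_1$, $y\partial_2$, $y\partial_3$. The covariant derivative along $y\partial_i$ acts on $\bar h$ as the infinitesimal rotation in the plane spanned by $\partial_t$ and $y\partial_i$. It follows that $P_{g_q}$ acts on the components of $\bar h$ by
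$$-\partial_t^2+3\partial_t+\mu.$$
Here $\mu=0$ on the trace-free part tangent to $T^3$, $\mu=4$ on the mixed part, and $\mu=6$ on the two remaining components. The exponents of the homogeneous solutions are, respectively,
$$\{0,3\},\qquad\{-1,4\},\qquad\{\tfrac12(3\pm\sqrt{33})\}.$$

The volume form is $e^{-3t}dt\wedge\vol_q$, so our bound on $f_1$ says that $e^{t/2}\bar f_1$ is bounded in $L^2(dt)$. Since $-\frac12$ is not an exponent, the Fourier transform gives a particular solution with the same bound. Its difference from $\bar h$ solves the homogeneous equation and is bounded in $L^2(e^{-3t}dt)$. So this difference involves only exponents smaller than $\frac32$, with bounded coefficients. The exponent $0$ contributes an element $\tau\in\mathcal T$. The other possible exponents are at most $-1$. Thus $h=\chi_0\tau+h'$ with
$$|\tau|+\nu^{-1/2}\|y^2h'\|_{L^2}\leq C.$$

\medskip
\emph{Step 2: inversion of $P$.} Since $P_{g_q}\tau=0$, the tensor $Ph'=f-P(\chi_0\tau)$ is bounded in $\mathcal F$. Apply \eqref{h2} to $h'$ with $W=y^2$. A unit ball at height $y$ has volume at least $\nu y^{-3}/C$, so \eqref{mean} bounds $\|h'\|_{C^{2,\alpha}}$. Hence $P:\mathcal E\to\mathcal F$ is an isomorphism, and the norm of its inverse is bounded by $C$.

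\medskip
\emph{Step 3: the nonlinear equation.} We use the Bianchi gauge of \cite{Bi}. For $g=g_0+h$ put
$$\Phi(h)=\Ric(g)+3g+\delta_g^*\xi,\qquad\xi=\delta_{g_0}h+\tfrac12\,d\operatorname{tr}_{g_0}h.$$
Then $\Phi(0)=E$ and $D\Phi(0)=\frac12P$. Write
$$\Phi(\chi_0\tau+h')=E+\big(\Phi(\chi_0\tau)-E\big)+\int_0^1D\Phi(\chi_0\tau+vh')\,h'\,dv.$$
The second term is supported in the cusp. If $g_0$ were equal to $g_q$, this term would vanish for $y\geq2y_0$, because $g_q+\tau$ is hyperbolic and $\tau$ has zero trace and zero divergence. So it is $O(e^{-y/2})$, and so are its derivatives with respect to $\tau$. The third term is a second order operator applied to $h'$. Its coefficients, as elements of $C^{0,\alpha}$, depend smoothly on $\tau$ and on $h'\in C^{2,\alpha}$.

Therefore $\Phi$ maps a fixed ball of $\mathcal E$ smoothly to $\mathcal F$, with a uniform bound on its second derivative. The inverse function theorem gives a solution of $\Phi(h)=0$ with $\|h\|_{\mathcal E}\leq C\epsilon$. The equation is elliptic, so all derivatives of $h$ are bounded.

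The Bianchi identity for $g$ gives $\nabla^*\nabla\xi=\Ric_g(\xi)$. We have $\xi\in L^2$, and $\Ric_g\leq-2g$ when $\epsilon_0$ is small. Integration by parts shows that $\xi=0$, so $g$ is Einstein.

\medskip
\emph{Step 4: decay.} The equation implies $|Ph|\leq2|E|+C\epsilon\sum_{i\leq2}|\nabla^ih|$. Let $t$ again be the distance to a base point, and take $W=e^{2\delta\min(t,j)}$ with $\delta=\sqrt\lambda/4$. By \eqref{ims} and the gap, $\|Wh\|\leq C\|WPh\|$. If $\epsilon_0$ is small, \eqref{h2} then gives $\|Wh\|\leq C\|WE\|$. Letting $j\to\infty$, we find $e^{2\delta t}h\in L^2$.

Outside the cusp the volume of unit balls is bounded below. Interpolation with the bounds on the derivatives gives $h=O(e^{-\delta t})$ there.

In the cusp, put $g_{q'}=g_q+\tau$ and $h_1=h'+g_0-g_q$. The weighted $L^2$ bounds on $h_1$ follow from those on $h'$. The mean of $|h_1|^2$ over a unit ball at height $y$ is at most a constant times $1/y$. Interpolation shows that $h_1$ tends to $0$ with all its derivatives.
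\end{proof}

\section{Proof of Theorem~\ref{theo2}}\label{secproof2}

\subsection{Opening the cusp}
Let $\epsilon>0$ be small. By Proposition~\ref{propconv}, for large $L$ the set $\{x\geq\epsilon/2\}$ lies in the tube part of $\Omega_L$, and $\|g_L-g_\U\|_{C^3}\leq\epsilon^2$ on it. On $X=\Omega_L\setminus T$ define
$$g_0=\chi(x/\epsilon)\,\gsd+\big(1-\chi(x/\epsilon)\big)\,g_L\quad\text{on }\{x\geq\epsilon\},$$
and $g_0=g_L$ elsewhere. We check the hypotheses of Proposition~\ref{proppert}, with constants independent of $\epsilon$ and $L$.

The curvature bounds and (H2) follow from Lemma~\ref{lemgeom} and Propositions~\ref{propconv} and~\ref{propsd}. The cross-section of the cusp is $S^1\times(i\R^2/\Lambda_L)$. It has bounded diameter and volume $\nu=4\pi^3\nu_L$.

On $X_1=\{x>\epsilon\}$, the metric $g_0$ is within $C\epsilon^2$ of $\gsd$ in $C^3$. On $X_2=X\setminus\{x\geq\sqrt\epsilon\}$, it is within $C\epsilon$ of $g_L$. Since $|d\log x|\leq C$, functions of $\log x/\log\epsilon$ provide $\chi_1,\chi_2$ as in Lemma~\ref{lemloc}, with gradients at most $C/|\log\epsilon|$. By Proposition~\ref{propgap} and Lemma~\ref{lemmodels}, $g_0$ has a uniform gap when $\epsilon$ is small.

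The error $E$ is supported in $\{\epsilon\leq x\leq2\epsilon\}$, and its $C^1$ norm is at most $C\epsilon^2$. By Lemma~\ref{lemtube} this shell has volume at most $C\nu\epsilon^{-2}$. Hence
$$\|E\|_{C^{0,\alpha}}+\nu^{-1/2}\|E\|_{L^2}\leq C\epsilon.$$

Fix a sufficiently small $\epsilon$, and then any sufficiently large $L$. Proposition~\ref{proppert} gives an Einstein metric $g_\infty$ on $X$. It satisfies \eqref{asympt}, because $g_0=g_L$ near $\partial\Omega_L$. In the cusp it has the form $g_{q'}+h_1$. It still has a gap, by Lemma~\ref{lemloc}. This proves the first part of the theorem.

\subsection{Closing the cusp}
From now on $L$ and $g_\infty$ are fixed, and constants may depend on them. Let $\s$ be a long slope, let $\gbh$ be the black hole defined by $(q',\s)$, and put $Y=y_\s^{4/5}$. On $X_\s$ define a metric $g_\s^0$ which equals $g_\infty$ outside $\{y\geq Y\}$ and is given on $\{Y\leq y\leq y_\s\}$ by
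$$g_\s^0=\big(1-\chi(y/Y)\big)\,g_\infty+\chi(y/Y)\,\gbh.$$

The curvature and its derivatives are bounded independently of $\s$. The level tori of $y$ have diameter at most $C/y$. So a unit ball at height $y$ has volume comparable to $y^{-3}$, up to and including the core. Thus (H2) holds without a cusp, for $\nu=y_\s^{-3}$.

On $\{y>\sqrt Y\}$, the difference $g_\s^0-\gbh$ tends to $0$ in $C^2$ as $|\s|\to\infty$, by \eqref{bhasympt} and the decay of $h_1$. We apply Lemma~\ref{lemloc} to $g_\infty$ and $\gbh$, with functions of $\log y/\log Y$. It gives a gap independent of $\s$.

The error $E$ is supported in $\{Y\leq y\leq2Y\}$ and tends to $0$ in $C^{0,\alpha}$. On this set
$$|E|\leq C\sum_{j\leq2}|\nabla^jh_1|+C(Y/y_\s)^3.$$
The set has volume at most $CY^{-3}$, and $y^2\nabla^jh_1\in L^2$. Therefore
$$\nu^{-1/2}\|E\|_{L^2}\leq Cy_\s^{3/2}\big(Y^{-2}+(Y/y_\s)^3\,Y^{-3/2}\big)=C\big(y_\s^{-1/10}+y_\s^{-3/10}\big).$$

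So for all but finitely many slopes, Proposition~\ref{proppert} gives an Einstein metric $g_\s$ on $X_\s$, and $\|g_\s-g_\s^0\|_{C^{2,\alpha}}\to0$ as $|\s|\to\infty$. It satisfies \eqref{asympt} because $g_\infty$ does. The infimum of the volumes of its unit balls is comparable to $y_\s^{-3}$, hence to $|\s|^{-3}$.

Finally, the Weyl curvature of $g_\s$ at height $y=Y$ tends to $0$. A K\"ahler metric satisfies $|W^+|^2=\mathrm{scal}^2/24$ at every point, for the complex orientation. So $g_\s$ is not K\"ahler for either orientation when $\s$ is long. \qed

\section{Proof of Theorem~\ref{theo1}}\label{secproof1}

Let $\mu\in H_1(T^3,\Z)$ be the meridian of $T$, and let $\gamma$ be the class of an orbit of \eqref{action}. The next lemma is the case of \cite[Lemma 2.2]{G} that we need. The circle action gives a direct proof.

\begin{lemma}\label{lemtop}
Let $\Omega\subset\C^2$ be a domain. Suppose it contains a connected open set $\Omega'$ which is invariant under \eqref{action} and contains $T$ and the origin. Then for every $k\in\Z$ there is a diffeomorphism $\Omega\to X_{\mu+k\gamma}$ which is the identity outside a compact set.
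\end{lemma}

\begin{proof}
The Hopf map $z\mapsto(z_1z_2,|z_1|^2-|z_2|^2)$ identifies $\Omega'/S^1$ with a connected open set $Q\subset\R^3$ containing $0$. Over $Q\setminus\{0\}$ it is a principal circle bundle $\mathcal H$, and $T$ is the preimage of a circle $K$.

On a small tubular neighbourhood of $T$ we use the coordinates $(\sigma,\arg z_1,\arg w)$. The action translates $\arg z_1$. The manifold $X_{\mu+k\gamma}$ is obtained by regluing this neighbourhood by $\arg z_1\mapsto\arg z_1+k\phi$, which is a bundle automorphism. So the surgery replaces $\mathcal H$ with another circle bundle $\mathcal H_k$ over the same base.

Let $B\subset Q$ be a small closed ball centred at $0$, and put $Q'=Q\setminus B$. Consider circle bundles over $Q'$ which are identified with $\mathcal H$ outside a compact set. Up to isomorphisms which respect these identifications outside a compact set, they are classified by their relative Euler class in
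$$H^2_c(Q',\Z)\simeq H_1(Q',\Z)=H_1(Q,\Z).$$
To compute this class, take transverse sections of the two associated line bundles which agree outside a compact set, and subtract their zero sets. For $\mathcal H_k$ the result is $\pm k[K]$.

Let $\Gamma$ be a loop in $Q$ based at $0$. After shrinking $B$, there is a compactly supported isotopy of $Q$ which translates a neighbourhood of $B$ once along $\Gamma$. Its final map $\Psi$ is the identity near $B$, so $\Psi_*\mathcal H$ is a bundle of the kind just described.

The function $z_1$ defines a transverse section of the line bundle associated with $\mathcal H$. Its zero set $Z$ is the intersection of $Q$ with a half-line starting at $0$. As a locally finite chain in $Q$, it has boundary $\pm\{0\}$. The class of $\Psi_*\mathcal H$ is $\pm[\Psi(Z)-Z]$. The chain swept out by $Z$ during the isotopy shows that this class is $\pm[\Gamma]$.

Since $Q$ is connected, we can choose $\Gamma$ so that $\Psi_*\mathcal H$ and $\mathcal H_k$ have the same class. Then $\Psi$ lifts to a bundle isomorphism $\mathcal H\to\mathcal H_k$ over $Q'$ which is the identity outside a compact set. Extend it by the identity over $B$ and over $\Omega\setminus\Omega'$.
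\end{proof}

Take $\Omega=\Omega'=\Omega_L$, with $L$ as in Theorem~\ref{theo2}. For large $k$, pull back $g_{\mu+k\gamma}$ by the diffeomorphism of Lemma~\ref{lemtop}. We obtain a non-K\"ahler Einstein metric on $\Omega$. It satisfies \eqref{asympt}, because the diffeomorphism is the identity near the boundary.

The infimum of the volumes of unit balls is an isometry invariant. For these metrics it is positive and comparable to $k^{-3}$. It therefore takes infinitely many values, and infinitely many of the metrics are pairwise non-isometric. \qed

\section{Deformations of the domain}

The analysis did not use the symmetry of $\partial\Omega_L$, so the result is stable.

\begin{cor}\label{coropen}
For large $L$, the conclusion of Theorem~\ref{theo1} holds for every domain which is sufficiently $C^\infty$-close to $\Omega_L$. In particular it holds for some domains with real analytic boundary.
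\end{cor}

\begin{proof}
Let $\mathcal N_L$ be the set of smooth functions $\varpi$ on $\C^2$ with $\|\varpi\|_{C^L}<\epsilon_L$. We choose $\epsilon_L<1/L$ so small that three conditions hold for all $\varpi\in\mathcal N_L$.
\begin{itemize}
\item The function $\rho_L+\varpi$ is strictly plurisubharmonic near $\overline\Omega_L$, and it defines a small smooth deformation $\Omega_{L,\varpi}$ of $\Omega_L$.
\item The domain $\Omega_{L,\varpi}$ contains a connected invariant open set which contains $T$ and the origin.
\item After being cut off in $\{u_0\leq u\leq u_0+1\}$, the function $\varpi$ has $C^L$ norm at most $1/L$ in the coordinates $\zeta$ on $\{|\sigma|<2\}$.
\end{itemize}

Take any sequence $\varpi_L\in\mathcal N_L$. The new defining functions still converge smoothly to $\rho$ on the cap. On the tube part, after division by $M^2$, they are restrictions of functions which converge to $|\sigma|^2-1$ uniformly with all derivatives. The scaling argument is uniform in such families, so Lemma~\ref{lemgeom} holds for $\Omega_{L,\varpi_L}$. The data of \eqref{ma} on the tube part now converge to those of $\U$, up to bounded additive constants, and this is enough for Proposition~\ref{propconv}. All later arguments apply unchanged.

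Thus the conclusion holds for $\Omega_{L,\varpi_L}$ when $L$ is large. Since the sequence was arbitrary, only finitely many of the sets $\mathcal N_L$ can contain a function for which it fails. The last assertion follows by approximating a defining function by polynomials.
\end{proof}

\end{document}
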